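\documentclass[11pt]{amsart}
\usepackage{amssymb, latexsym}

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\g}{\mathfrak g}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\h}{\mathfrak h}
\newcommand{\oo}{\mathfrak o}
\newcommand{\OO}{\mathbb O}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Tw}{\mathsf T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title[Simple affine VOAs at noncritical level]{Irreducible modules of simple affine \\ vertex operator algebras at every noncritical level}
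\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the irreducible weak modules from the category $\mathcal O$ of the simple affine vertex operator algebra $L(k,0)$, for every simple Lie algebra and every level $k\neq -h^\vee$. When $k+h^\vee$ is a positive rational number, we attach a nilpotent orbit to each weight, and we prove that a weight occurs exactly when its orbit is that of the vacuum. We then prove that there are finitely many irreducible modules if and only if this orbit is distinguished, and that the category is semisimple if and only if $k$ is admissible. The classification contains the description by left cells conjectured by Shan, Yan and Zhao. For type $G_2$ we count the irreducible modules at all non-admissible levels.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\hg$ be the affine Lie algebra of a simple Lie algebra $\g$. For $k\ne -h^\vee$, the irreducible $\hg$-module $L(k,0)$ is a simple vertex operator algebra (VOA). A basic problem is to decide which irreducible highest weight $\hg$-modules are modules for this VOA. For $k\in\Z_{\ge0}$ they are the integrable ones \cite{FZ}.

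Adamovi\'c and Milas \cite{AM} conjectured that $L(k,0)$ is rational in the category $\mathcal O$ at every admissible level. Axtell and Lee \cite{AL} proved this for type $G_2$ and $k=-\frac53,-\frac43,-\frac23$, and Axtell \cite{Ax} treated further levels. Arakawa \cite{Ar} then proved the whole conjecture and classified the irreducible modules at admissible levels.

At non-admissible levels, classifications have been obtained for particular algebras and families, such as $D_4$ and $G_2$ at level $-2$ \cite{P,ADFLM}. Shan, Yan and Zhao attached a nilpotent orbit to each integer level $k>-h^\vee$ in the simply-laced types \cite{SYZ1}. When this orbit is distinguished, they conjectured that the irreducible modules in the vacuum block correspond to a left cell of the affine Weyl group \cite[Conjecture 5.2.1]{SYZ2}. The case of type $D$ at level $-1$ is treated in \cite{Jin,Jain}. Recently the generators of the maximal ideal were determined at all noncritical levels \cite{JSW}, and the quasi-lisse levels were classified \cite{ADS}. To our knowledge the classification of modules has remained open in general.

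In this paper, we solve this problem for all $\g$, all $k\neq-h^\vee$ and all highest weights, integral or not. Only the case $k+h^\vee\in\Q_{>0}$ needs attention. We attach to each weight $\lambda$ a nilpotent orbit $\OO(\lambda)$, using the two-sided cells of its integral Weyl group. Our main result (Theorem \ref{thm-main}) is
\[ L(k,\lambda-\rho)\ \text{ is a weak $L(k,0)$-module}\quad\Longleftrightarrow\quad \OO(\lambda)=\OO(\rho). \]
It follows that each block contributes either nothing or one left cell (Corollary \ref{cor-cell}). This proves the parametrization conjectured in \cite{SYZ2}, with no hypothesis on the type, the denominator of the level or the orbit. The number of irreducible modules is finite exactly when $\OO(\rho)$ is distinguished (Theorem \ref{thm-finite}). The converse of the Adamovi\'c--Milas conjecture also holds (Theorem \ref{thm-ss}). In type $G_2$ there are four families of non-admissible levels with finitely many irreducible modules, and we count these modules (Theorem \ref{thm-G2}).

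We do not compute singular vectors. The characters of $L(k,0)$-modules are cut out by a system of differential equations, which is modular invariant by the method of Zhu and Miyamoto \cite{Z,M}. As in Verlinde's formula \cite{V}, the transformation $\tau\mapsto-1/\tau$ turns central operators into translation operators. These play the part of the projective functors of \cite{BG}. The same transformation carries any weight to an integral one with the same orbit, and integral weights are handled by twisting functors. The critical level, where there is no conformal vector, is not considered.

\section{Preliminaries}

\subsection{The VOA $L(k,0)$}
Let $\h$, $\Delta$ and $W$ be a Cartan subalgebra, the root system and the Weyl group of $\g$. We identify $\h^*$ with $\h$ by the invariant form for which long roots have square length $2$. Thus $\alpha^\vee=r_\alpha\alpha$ with $r_\alpha=2/(\alpha,\alpha)$. Let $P$, $P^\vee$ and $Q^\vee$ be the weight, coweight and coroot lattices.

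Let $N(k,0)$ be the vacuum module of level $k$ and $J(k,0)$ its maximal proper submodule, so that $L(k,0)=N(k,0)/J(k,0)$. Put $\kappa=k+h^\vee\neq0$. If $\kappa\notin\Q_{>0}$, then $J(k,0)=0$ by \cite{GK}, and every module of level $k$ from the category $\mathcal O$ is a weak $L(k,0)$-module. \emph{Unless stated otherwise, we assume $\kappa\in\Q_{>0}$.}

For $\lambda\in\h$, let $M_\lambda$ and $L_\lambda=L(k,\lambda-\rho)$ be the Verma module and the irreducible module of highest weight $k\Lambda_0+\lambda-\rho$, graded by $L_0$. Thus $L_\rho=L(k,0)$. Set
\[ \Sigma=\{\lambda\in\h \mid L_\lambda \text{ is a weak $L(k,0)$-module}\}. \]
By the $A(V)$-theory \cite{FZ,Z}, we have $\lambda\in\Sigma$ if and only if the zero mode $o(v)$ kills the highest weight vector of $L_\lambda$ for every $v\in J(k,0)$ of $\h$-weight zero.

\subsection{Integral Weyl groups}
The groups $\hat W=W\ltimes\kappa Q^\vee$ and $\widetilde W=W\ltimes\kappa P^\vee$ act on $\h$ by affine maps. A \emph{coset} will mean a set $\Xi=\lambda+P$. The real root $\alpha+j\delta$ is \emph{integral} for $\Xi$ if $(\lambda,\alpha^\vee)+j\kappa r_\alpha\in\Z$. The reflections in the integral roots generate a Coxeter group $W_\Xi\subset\hat W$, which preserves $\Xi$. We call $\xi\in\Xi$ \emph{dominant} if $(\xi,\alpha^\vee)+j\kappa r_\alpha\ge0$ for all positive integral roots. Its stabilizer in $\hat W$ is then a finite standard parabolic subgroup $W_I$ of $W_\Xi$, with longest element $w_I$. Each $\lambda\in\Xi$ is uniquely $w_\lambda\xi$ with $\xi$ dominant and $w_\lambda$ longest in $w_\lambda W_I$.

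Let $C_w=\sum_yP_{y,w}(1)\,y\in\C[W_\Xi]$ be the Kazhdan--Lusztig basis. In the vector space with basis $[\mu]$, $\mu\in\h$, put $p_\lambda=\sum_\mu[M_\mu:L_\lambda]\,[\mu]$. The character formula of Kashiwara and Tanisaki \cite[Theorem 1.1]{KT} says that
\begin{equation}\label{eq-KT} p_\lambda=|W_I|^{-1}\,C_{w_\lambda}[\xi]. \end{equation}
Define the function $c_M$ on $\h$ by $\ch M=\sum_\mu c_M(\mu)\ch M_\mu$, and write $c_\lambda=c_{L_\lambda}$. Then $\langle c_\lambda,p_\mu\rangle=\delta_{\lambda\mu}$.

Let $x\in\widetilde W$. After multiplying $x$ on the right by an element of $W_\Xi$, we may assume that it sends the positive integral roots of $\Xi$ to those of $x\Xi$. We then call $x$ a \emph{transport}. It induces an isomorphism of Coxeter systems, so $xp_\lambda=p_{x\lambda}$ for $\lambda\in\Xi$.

\subsection{Cells and nilpotent orbits}
Let $H'$ be a semisimple adjoint group with root lattice $X'$, and let $W'=W(H')\ltimes X'$. Nilpotent orbits are ordered by inclusion of closures. Let $\pi$ be an irreducible representation of $W'$, and let $t\in\operatorname{Hom}(X',\C^\times)$ be a weight of $\pi$. The Weyl group of $Z_{H'}(t)^\circ$ acts on the $t$-weight space. To any irreducible constituent, the Springer correspondence attaches a nilpotent orbit of $Z_{H'}(t)^\circ$. We normalize it so that the trivial representation gives the zero orbit. The $H'$-orbit containing this orbit depends only on $\pi$, and we call it the \emph{support} of $\pi$. The dual of $\pi$ has the same support.

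We use the following known facts.
\begin{enumerate}
\item[(C1)] \cite[Theorem 4.8]{L4}, \cite[Theorem 4]{B}. There is a map $w\mapsto\oo(w)=\oo(w^{-1})$ from $W'$ onto the set of nilpotent orbits of $H'$, whose fibers are the two-sided cells. The basis $C_w$ has nonnegative structure constants, and $C_y$ occurs in some $C_aC_wC_b$ if and only if $\oo(y)\le\oo(w)$. The orbit $\oo(w)$ is regular only for $w=1$. The Springer fiber of $\oo(w_I)$ has dimension $\ell(w_I)$.
\item[(C2)] \cite{L2}. Let $\Gamma$ be a left cell in a two-sided cell $\mathbf c$. Then $\Gamma$ meets every right cell in $\mathbf c$. If $y\in\mathbf c$ and $C_y$ occurs in $C_aC_w$ with $w\in\Gamma$, then $y\in\Gamma$. Each $C_x$ with $x\in\mathbf c$ acts nontrivially on the cell module $[\Gamma]$. For $y,y'\in\Gamma$, there is $x\in\mathbf c$ such that $C_{y'}$ occurs in $C_xC_y$.
\item[(C3)] \cite[Theorems 4.8 and 8.1]{L4}, \cite{LX}. Every two-sided cell meets a finite standard parabolic subgroup. It is finite if and only if its orbit is distinguished. It contains a right cell whose elements have no left descent in $W(H')$.
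\item[(C4)] \cite{Ka}, \cite[Theorem 3.4]{L3}, \cite[Theorem 4.2]{L4}. If $\pi$ has support $\oo$, then $\pi(C_x)=0$ unless $\oo(x)\ge\oo$, and $\pi(C_x)\ne0$ for some $x$ with $\oo(x)=\oo$.
\end{enumerate}

Let $n_\alpha$ be the denominator of $\kappa r_\alpha$. The vectors $n_\alpha\alpha^\vee$ form a root system, of the type of $\Delta$ or of its dual. Let $H$ be its adjoint group, $X$ its root lattice, and $\mathbb T=\operatorname{Hom}(X,\C^\times)$ the maximal torus. Note that $\kappa X\subset P$. For $\lambda\in\h$ define
\[ s_\lambda\in\mathbb T,\qquad s_\lambda(\gamma)=e^{2\pi i(\lambda,\gamma)}. \]
Checking on simple roots, we see that $s_\lambda=s_\mu$ if and only if $\lambda-\mu\in P+\kappa P^\vee$. In that case a transport carries the coset of $\lambda$ to that of $\mu$.

Put $H_s=Z_H(s)^\circ$, with root lattice $X_s$. Let $s=s_\lambda$ and $\Xi=\lambda+P$. There is an integral root $\alpha+j\delta$ if and only if $s(n_\alpha\alpha^\vee)=1$, and then $j$ runs over a class modulo $n_\alpha$. Hence $W_\Xi\cong W(H_s)\ltimes X_s$, where $\gamma\in X_s$ acts as the translation by $\kappa\gamma$. We define
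\[ \oo(\lambda)=\oo(w_\lambda)\subset\operatorname{Lie}H_s,\qquad \OO(\lambda)=H\cdot\oo(\lambda),\qquad \OO_k=\OO(\rho). \]
By (C4), a transport changes $\oo(\lambda)$ by the action of its linear part. In particular it preserves $\OO(\lambda)$.

\subsection{Twisting functors}
Let $e,f$ be the Chevalley generators of a simple root of $\hg$, with reflection $r$. Let $Z$ be a weight module on which $e$ is locally nilpotent. Let $Z^{\rm tor}$ be the kernel of $Z\to Z[f^{-1}]$. Let $\Tw Z$ be its cokernel, twisted by the standard lift of $r$. This is Arkhipov's twisting functor (see \cite{AS,Ar0}). It has the following properties.
\begin{enumerate}
\item[(T1)] An exact sequence $0\to Y\to Z\to Z'\to0$ gives an exact sequence $(Z')^{\rm tor}\to\Tw Y\to\Tw Z\to\Tw Z'\to0$.
\item[(T2)] $\Tw(Z\otimes\mathbb E)\cong\Tw Z\otimes\mathbb E$ if $\mathbb E$ is integrable.
\item[(T3)] If $M$ lies in finitely many blocks of $\mathcal O$, then so does $\Tw M$, and $c_{\Tw M}=r\,c_M+c_{M^{\rm tor}}$.
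\end{enumerate}
The first two hold because localization is exact, and because a module on which $e$ and $f$ are locally nilpotent is isomorphic to its twist. The third is the usual character formula.

\section{Trace functions and theta functions}

\subsection{Differential equations for characters}
For $\operatorname{Im}\tau>0$ and $z\in\h$, put
\[ E_\lambda(\tau,z)=e^{2\pi i(\lambda,z)+\pi i\tau(\lambda,\lambda)/\kappa},\qquad Z_M(v)=\tr_MY(v,1)e^{2\pi i(\tau L_0+z)}\quad(v\in N(k,0)). \]
Then $Z_{M_\lambda}(\mathbf 1)=E_\lambda/R$, where $R$ is the Weyl--Kac denominator, suitably normalized. For $\gamma,\nu\in\h$ we define operators on holomorphic functions $F(\tau,z)$ by
\begin{gather*}
A_\gamma F=F(\tau,z+\gamma),\qquad B_\nu F=E_\nu\, F(\tau,z+\tau\nu/\kappa),\\
SF=(-i\tau)^{-\dim\h/2}e^{-\pi i\kappa(z,z)/\tau}F(-1/\tau,z/\tau).
\end{gather*}
Then $A_\gamma E_\lambda=e^{2\pi i(\lambda,\gamma)}E_\lambda$ and $B_\nu E_\lambda=E_{\lambda+\nu}$. Moreover $S^2F=F(\tau,-z)$ and
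\begin{equation}\label{eq-SAB} SA_\gamma=B_{\kappa\gamma}S,\qquad SB_{\kappa\gamma}=A_{-\gamma}S. \end{equation}
Let $\cT$ be the span of the theta functions $\sum_{\gamma\in\Lambda}e^{2\pi i(b,\gamma)}E_{a+\gamma}$ and of all their derivatives in $a$ and $b$. Here $a,b\in\h$, and $\Lambda$ is any lattice commensurable with $P$. Poisson summation gives $S\cT=\cT$.

\begin{Prop}\label{prop-S}
There are differential operators $D_v$ in $z$, with coefficients meromorphic in $(\tau,z)$, such that $Z_{M_\lambda}(v)=D_v(E_\lambda/R)$ for all $\lambda$. Let $\fS$ be the space of holomorphic functions $F$ with $D_v(F/R)=0$ for all $v\in J(k,0)$. Then:
\begin{enumerate}
\item $\fS$ is stable under $W$, $S$, $A_\gamma$ and $B_{\kappa\gamma}$ for $\gamma\in P^\vee$;
\item $\fS\cap\cT$ is stable under $\sum_{\nu'\in W\nu}B_{\nu'}$ for $\nu\in P$.
\end{enumerate}
\end{Prop}

The proof is given in Appendix A.

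Call a function $\varphi$ on $\h$ \emph{moderate} if it is supported on finitely many cosets and $\sum_\lambda|\varphi(\lambda)|e^{-\epsilon|\lambda|^2}<\infty$ for all $\epsilon>0$. Then $F_\varphi=\sum_\lambda\varphi(\lambda)E_\lambda$ is holomorphic. Each $c_\lambda$ is moderate. Indeed, $\ch L_\lambda$ is dominated by $\ch M_\lambda$, so $R\ch L_\lambda$ converges absolutely at points with arbitrarily small $\operatorname{Im}\tau$ and $\operatorname{Im}z$. Put
\[ \cN=\operatorname{span}\{p_\lambda\mid\lambda\notin\Sigma\}. \]

\begin{Lem}\label{lem-based}
For moderate $\varphi$, we have $F_\varphi\in\fS$ if and only if $\varphi$ vanishes on $\cN$.
\end{Lem}

\begin{proof}
Traces are additive along composition series. Hence the expansion of $D_v(F_\varphi/R)$ is $\sum_\lambda\langle\varphi,p_\lambda\rangle Z_{L_\lambda}(v)$. By uniqueness of Fourier and Dirichlet expansions, the function vanishes if and only if this formal series does. For $v\in J(k,0)$, the terms with $\lambda\in\Sigma$ are zero. Suppose that $\langle\varphi,p_\lambda\rangle\ne0$ for some $\lambda\notin\Sigma$. Since $\kappa>0$, we can choose such a $\lambda$ whose affine highest weight is maximal. The coefficient of that weight in the series is $\langle\varphi,p_\lambda\rangle$ times the eigenvalue of $o(v)$ on the highest weight vector. This is nonzero for some $v\in J(k,0)$.
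\end{proof}

\subsection{Symmetries of the set $\Sigma$}

\begin{Lem}\label{lem-stable}
The space $\cN$ is stable under $\widetilde W$, and under the operators $m_\nu:[\lambda]\mapsto\sum_{\nu'\in W\nu}[\lambda+\nu']$ for $\nu\in P$. In particular $\Sigma$ is stable under transports.
\end{Lem}

\begin{proof}
The space $\cN$ is the common kernel of the $c_\lambda$ with $\lambda\in\Sigma$. So stability under $\widetilde W$ follows from Proposition \ref{prop-S}(1) and Lemma \ref{lem-based}.

For a coset $\Xi$, the quotient $\C[\Xi]/(\cN\cap\C[\Xi])$ is now a finitely generated module over the group algebra of $\kappa X$. By Krull's intersection theorem, its elements are separated by functionals $\varphi$ that factor through finite-dimensional quotient modules. Such a $\varphi$ is an exponential polynomial on each class modulo $\kappa X$, so $F_\varphi\in\fS\cap\cT$. By Proposition \ref{prop-S}(2) and Lemma \ref{lem-based}, the function $\varphi\circ m_\nu$ also vanishes on $\cN$. Hence $m_\nu\cN\subset\cN$.
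\end{proof}

\begin{Prop}\label{prop-ideal}
If $\lambda\in\Sigma$, $s_\mu=s_\lambda$ and $\oo(\mu)\ge\oo(\lambda)$, then $\mu\in\Sigma$.
\end{Prop}

\begin{proof}
After a transport, $\lambda$ and $\mu$ lie in one coset $\Xi$. Let $\xi,\xi'\in\Xi$ be dominant, with stabilizers $W_I,W_{I'}$. For $x$ longest in $W_IxW_{I'}$, let $\theta_x:\C[W_\Xi\xi]\to\C[W_\Xi\xi']$ be the $W_\Xi$-homomorphism with $\theta_x[\xi]=p_{x\xi'}$. These form a basis of all $W_\Xi$-homomorphisms. By \eqref{eq-KT} they correspond to right multiplication by $C_x/|W_I|$. So they have nonnegative matrices in the basis $\{p_\eta\}$.

We prove that $\theta_x$ maps $\cN\cap\C[W_\Xi\xi]$ into $\cN$, by induction on $d(x)=|x\xi'-\xi|$. Suppose that $r$ is a reflection with $ry<y$. Its hyperplane weakly separates $\xi$ from $y\xi'$. (All points of $W_\Xi\xi\cup W_\Xi\xi'$ have the same imaginary part, which we ignore.) So $d(ry)\le d(y)$, with equality only if $r$ fixes $\xi$ or $y\xi'$. Therefore $p_{y\xi'}$ is the sum of the $W_I$-orbit of $[y\xi']$ and of terms strictly closer to $\xi$.

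Take $\nu=x\xi'-\xi\in P$. The component of $m_\nu$ from $\C[W_\Xi\xi]$ to $\C[W_\Xi\xi']$ is a $W_\Xi$-homomorphism. It sends $[\xi]$ to a sum of points at distance $d(x)$ from $\xi$, one of which is $[x\xi']$. Hence it equals a sum of maps $\theta_y$ with $d(y)=d(x)$, including $\theta_x$, plus a linear combination of maps $\theta_y$ with $d(y)<d(x)$. By Lemma \ref{lem-stable} and induction, the first sum preserves $\cN$. Its terms have nonnegative matrices and $\cN$ is spanned by basis vectors. So $\theta_x$ preserves $\cN$.

Now write $\mu=w_\mu\xi$ and $\lambda=w_\lambda\xi'$, and suppose that $\mu\notin\Sigma$. By (C1), $C_{w_\lambda}$ occurs in some $C_aC_{w_\mu}C_b$. Since $w_\mu$ and $w_\lambda$ are longest in their cosets, it also occurs in $C_aC_{w_\mu}(C_{w_I}C_bC_{w_{I'}})$. The product in parentheses is a nonnegative combination of elements $C_x$ as above. Thus $p_\lambda$ occurs in some $C_a\theta_x(p_\mu)\in\cN$, and $\lambda\notin\Sigma$.
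\end{proof}

\subsection{Changing the coset}
For $s,t\in\mathbb T$, let $\cT(s,t)$ be the space of functions $\varphi$ on $\{\lambda\mid s_\lambda=s\}$ such that $\varphi(\lambda+\kappa\gamma)=t(\gamma)\varphi(\lambda)$ for $\gamma\in X$. We identify $\varphi$ with $F_\varphi$. Then $\cT(s,t)$ is the subspace of $\cT$ on which $A_\gamma=s(\gamma)$ and $B_{\kappa\gamma}=t(\gamma)^{-1}$ for all $\gamma\in X$. So \eqref{eq-SAB} gives $S\cT(s,t)=\cT(t,s^{-1})$.

Put $H_{s,t}=Z_H(s,t)^\circ$, and let $n_\alpha\alpha^\vee$ be a root of this group. On each coset $\Xi$, all reflections of $W_\Xi$ in the direction of $\alpha$ act in the same way on $\varphi\in\cT(s,t)$. This defines an operator $\sigma_\alpha$ on $\cT(s,t)$. These operators give an action of the Weyl group $W(H_{s,t})$.

\begin{Lem}\label{lem-sigma}
The map $S:\cT(s,t)\to\cT(t,s^{-1})$ commutes with each $\sigma_\alpha$.
\end{Lem}

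\begin{proof}
Write $\kappa r_\alpha=m/n$ with $n=n_\alpha$. Write $\lambda=y\alpha/2n+\lambda^\perp$ with $\lambda^\perp\perp\alpha$. On the support of $\varphi$ we have $y\in\Z$, and $\varphi$ has period $2mn$ in $y$. So $F_\varphi=\sum_{y\bmod 2mn}\vartheta_yF_y$. Here $\vartheta_y$ is a theta function of the $\alpha$-component of $z$, and $F_y$ depends only on $\tau$ and the orthogonal component. The operator $S$ acts on the two factors separately. On the $\vartheta_y$ it acts by a multiple of the matrix $(e^{-2\pi iyy'/2mn})$.

The operator $\sigma_\alpha$ replaces $y$ by $-y-2jm$, where $y+jm\equiv0\pmod n$. Modulo $2mn$ this is $uy$, where $u\equiv-1\pmod{2m}$ and $u\equiv1\pmod{2n}$. Since $u^2\equiv1\pmod{2mn}$, multiplication by $u$ commutes with the matrix.
\end{proof}

For a nilpotent orbit $\mathfrak e$ of $H_{s,t}$, let $\cT(s,t,\mathfrak e)$ be the sum of the irreducible $W(H_{s,t})$-submodules of $\cT(s,t)$ whose Springer orbit is $\mathfrak e$.

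\begin{Lem}\label{lem-theta}
Let $0\ne\varphi\in\cT(s,t,\mathfrak e)$. There is a weight $\lambda$ with $s_\lambda=s$ and $\oo(\lambda)=H_s\mathfrak e$. For any such $\lambda$, we have $\lambda\in\Sigma$ if and only if $F_\varphi\in\fS$.
\end{Lem}

\begin{proof}
Put $\oo=H_s\mathfrak e$. Restrict $\varphi$ to an orbit $W_\Xi\xi$ on which it is nonzero. The restriction generates a finite-dimensional $W_\Xi$-module on which translations act diagonally. This module is therefore semisimple, and all its constituents have support $\oo$.

By \eqref{eq-KT}, $\langle\varphi,p_\lambda\rangle$ is a multiple of $(C_{w_\lambda^{-1}}\varphi)(\xi)$. By (C4), it vanishes unless $\oo(\lambda)\ge\oo$. Also by (C4), the two-sided ideal spanned by the $C_x$ with $\oo(x)\le\oo$ does not kill the restriction. So $\langle\varphi,p_\lambda\rangle\neq0$ for some $\lambda$ with $\oo(\lambda)\le\oo$, and then $\oo(\lambda)=\oo$. The last assertion now follows from Lemma \ref{lem-based} and Proposition \ref{prop-ideal}.
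\end{proof}

\begin{Prop}\label{prop-transfer}
Let $\lambda=w_\lambda\xi\in\Xi$ and $s=s_\lambda$, and let $W_I$ be the stabilizer of $\xi$. Let $\pi$ be an irreducible representation of $W_\Xi$ with support $\oo(\lambda)$ and with $\pi^{W_I}\ne0$. Let $t\in\mathbb T$ restrict on $X_s$ to a weight of $\pi$. Then there is a weight $\mu$ such that $s_\mu=t$, $\OO(\mu)=\OO(\lambda)$, and $\mu\in\Sigma$ if and only if $\lambda\in\Sigma$.
\end{Prop}

\begin{proof}
Take $0\ne v\in\pi^{W_I}$, and a nonzero functional $u$ on $\pi$ that factors through the $t$-weight space. The function $w\xi\mapsto\langle u,wv\rangle$ on $W_\Xi\xi$ generates a copy of $\pi^*$. The stabilizer of $\xi$ in $\hat W$ lies in $W_\Xi$. So the sets $W_\Xi\xi+\kappa\gamma$, for $\gamma\in X/X_s$, are disjoint. Our function therefore extends to an element of $\cT(s,t)$ supported on their union.

Let $\varphi$ be a nonzero component of this element in some $\cT(s,t,\mathfrak e)$. Its restriction to $W_\Xi\xi$ is a nonzero vector of $\pi^*$, so $H_s\mathfrak e=\oo(\lambda)$. By Lemma \ref{lem-sigma}, we have $0\neq S\varphi\in\cT(t,s^{-1},\mathfrak e)$. Lemma \ref{lem-theta} gives $\mu$ with $s_\mu=t$ and $\oo(\mu)=H_t\mathfrak e$. By that lemma and Proposition \ref{prop-S}(1),
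\[ \lambda\in\Sigma\iff F_\varphi\in\fS\iff SF_\varphi\in\fS\iff\mu\in\Sigma. \qedhere \]
\end{proof}

The representations needed to apply this proposition are supplied by the next lemma, which is proved in Appendix B.

\begin{Lem}\label{lem-pi}
In the notation above, let $\mathbf c$ be the two-sided cell of $w_\lambda$. Consider the irreducible representations $\pi$ with support $\oo(\lambda)$ and $\pi^{W_I}\ne0$.
\begin{enumerate}
\item If $\mathbf c$ is infinite, then infinitely many weights occur in these representations.
\item If $\mathbf c$ is finite, then $X_s$ acts trivially on one of them.
\end{enumerate}
\end{Lem}

\section{Irreducible modules}

\subsection{Integral weights}

\begin{Lem}\label{lem-tensor}
Let $\lambda,\mu\in P$, and let $\mathbb E$ be an integrable $\hg$-module of level $0$. If $L_\mu$ is a subquotient of $L_\lambda\otimes\mathbb E$, then $\oo(\mu)\ge\oo(\lambda)$.
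\end{Lem}

\begin{proof}
Put $\Omega=P+\kappa Q^\vee$. Consider the modules $M\otimes\mathbb E'$, where $\mathbb E'$ is integrable of level $0$, $M$ lies in finitely many blocks of $\mathcal O$, and all composition factors $L_\nu$ of $M$ satisfy $\nu\in\Omega$ and $\oo(\nu)\ge\oo(\lambda)$. Let $\mathcal K$ be the smallest class of weight modules that contains them and is closed under subquotients, extensions and directed unions.

By (C1) and transport, the span of the $p_\nu$ with $\nu\in\Omega$ and $\oo(\nu)\not\ge\oo(\lambda)$ is stable under $\hat W$. So by (T2) and (T3), each twisting functor $\Tw$ takes generators of $\mathcal K$ to generators. By (T1), the class $\{Z\in\mathcal K\mid\Tw Z\in\mathcal K\}$ has the three closure properties. Hence $\Tw\mathcal K\subset\mathcal K$.

Put $\Sigma'=\{\nu\in\Omega\mid L_\nu\in\mathcal K\}$, so that $\mu\in\Sigma'$. By (T3), the span of the $p_\nu$ with $\nu\in\Omega\setminus\Sigma'$ is stable under $\hat W$. Thus $\Sigma'$ is stable under transports in $\hat W$, and under moving $w_\nu$ within its left cell.

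By (C3), choose $u$ in a finite standard parabolic subgroup of $W_P$ with $\oo(u)=\oo(\mu)$. This subgroup fixes a point of the closed fundamental alcove of $W_P$. Inside that alcove, choose an alcove of $\hat W$ whose closure contains the point. The element of $\hat W$ that moves it to the fundamental alcove of $\hat W$ is a transport. After applying it, we have $\mu\in\Xi$ and $u\in W_\Xi\cap W_{\mathfrak l}$, where $\mathfrak l$ is a finite-dimensional standard Levi subalgebra of $\hg$. Here $W_\Xi\cap W_{\mathfrak l}$ is the integral Weyl group for $\mathfrak l$, and it is standard parabolic in $W_\Xi$.

We now keep only the summands of our modules whose weights lie in $\Xi-\rho$. Call such a module \emph{null} if it is a union of modules from the category $\mathcal O$ of $\mathfrak l$ whose Weyl numerators are killed by $C_u$. By the Kazhdan--Lusztig formula for $\mathfrak l$, the element $C_u$ acts on the numerators of the irreducible $\mathfrak l$-modules by a nonnegative matrix. So being null is preserved by subquotients, extensions and directed unions. It is also preserved by tensoring with $\mathbb E'$, which is a sum of finite-dimensional $\mathfrak l$-modules. The denominators of $\hg$ and $\mathfrak l$ differ by an invertible $W_{\mathfrak l}$-invariant factor. Hence a module $M$ from finitely many blocks of $\mathcal O$ is null if and only if $C_uc_M=0$.

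By (C1), $C_uc_\nu\ne0$ implies $\oo(\nu)\le\oo(\mu)$. Suppose that $\oo(\mu)\not\ge\oo(\lambda)$. Then the generators of $\mathcal K$ are null, and so $C_uc_\nu=0$ for all $\nu\in\Sigma'\cap\Xi$. But by (C2), we have $C_uc_\nu\ne0$ for some $\nu$ in the left cell of $\mu$. This is a contradiction.
\end{proof}

\begin{Prop}\label{prop-integral}
For $\lambda\in P$ we have $\oo(\lambda)\le\OO_k$, with equality if and only if $\lambda\in\Sigma$.
\end{Prop}

\begin{proof}
If equality holds, then $\lambda\in\Sigma$ by Proposition \ref{prop-ideal}, since $\rho\in\Sigma$. For the other assertions, the same proposition allows us to move $w_\lambda$ within its left cell. By (C2) and (C3), we may thus assume that $w_\lambda$ has no left descent in $W$. Then the top space $U$ of $L_\lambda$ is finite-dimensional, and $\mathbb E=U[t,t^{-1}]$ is integrable of level $0$.

The skew-symmetry of the action of $N(k,0)$ on $L_\lambda$ gives a surjective graded $\hg$-homomorphism
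\[ N(k,0)\otimes\mathbb E\to L_\lambda,\qquad v\otimes ut^n\mapsto\Res_x x^ne^{xL_{-1}}Y(v,-x)u. \]
Passing to contragredient modules, we get a nonzero map $L_\lambda\otimes\mathbb E^\vee\to N(k,0)^\vee$. Its image contains the socle $L_\rho$, so $\OO_k\ge\oo(\lambda)$ by Lemma \ref{lem-tensor}. If $\lambda\in\Sigma$, the first map factors through $L_\rho\otimes\mathbb E$, and the same lemma gives $\oo(\lambda)\ge\OO_k$.
\end{proof}

\subsection{The classification}

We can now prove our main result.

\begin{Thm}\label{thm-main}
Let $\g$ be any simple Lie algebra and let $k+h^\vee\in\Q_{>0}$. Every $\lambda\in\h^*$ satisfies $\OO(\lambda)\le\OO_k$. The module $L(k,\lambda-\rho)$ is a weak $L(k,0)$-module if and only if $\OO(\lambda)=\OO_k$.
\end{Thm}

\begin{proof}
We find $\mu$ with $s_\mu=1$ and $\OO(\mu)=\OO(\lambda)$, such that $\mu\in\Sigma$ if and only if $\lambda\in\Sigma$. A transport then moves $\mu$ into $P$, and Proposition \ref{prop-integral} finishes the proof.

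We use induction on the rank of $X_s$, where $s=s_\lambda$. If the cell of $w_\lambda$ is finite, we apply Lemma \ref{lem-pi}(2) and Proposition \ref{prop-transfer} with $t=1$. This includes the case of rank zero.

Suppose that the cell is infinite, and put $X''=X\cap\Q X_s$. Only finitely many characters of $X''$ are trivial on a set of roots of $H$ that spans $\Q X_s$. By Lemma \ref{lem-pi}(1), some weight of a suitable $\pi$ extends to a character of $X''$ outside this finite set. Since $X/X''$ is free, we can extend it further to $t\in\mathbb T$ that is nontrivial on every root outside $X''$. Then $X_t$ has smaller rank than $X_s$. Proposition \ref{prop-transfer} and the induction hypothesis now give $\mu$.
\end{proof}

\begin{Cor}\label{cor-cell}
Let $\xi\in\Xi$ be dominant with stabilizer $W_I$. If $\OO(\xi)\neq\OO_k$, then the block of $\xi$ contains no irreducible $L(k,0)$-module. If $\OO(\xi)=\OO_k$, then those it contains are the $L_{w\xi}$ with $w$ in the left cell of $w_I$. The second case holds for the block of $L(k,0)$.
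\end{Cor}

\begin{proof}
Let $\lambda=w_\lambda\xi$ and $s=s_\xi$. Since $C_{w_\lambda}$ occurs in $C_{w_\lambda}C_{w_I}$, we have $\oo(\lambda)\le\oo(\xi)$. So $\OO(\lambda)\le\OO(\xi)\le\OO_k$. The $s$-fixed locus of an $H$-orbit is smooth, with tangent space $[\operatorname{Lie}H_s,e]$ at a point $e$. Hence the $H_s$-orbits in it are open and closed. Therefore $\OO(\lambda)=\OO(\xi)$ if and only if $\oo(\lambda)=\oo(\xi)$. By (C2), this means that $w_\lambda$ lies in the left cell of $w_I$.
\end{proof}

\begin{Rmk}
By \eqref{eq-KT}, the characters in Corollary \ref{cor-cell} form the dual basis of the left cell module of $w_I$. For the vacuum block this is the description predicted in \cite[Conjecture 5.2.1]{SYZ2}.

The orbit $\oo(\xi)$ is easy to compute. Let $\sigma$ be the Macdonald representation of $W(H_s)$ generated by the product of the positive roots of $W_I$. Then $\oo(\xi)$ is the support of $\sigma\otimes\operatorname{sgn}$. Indeed, this support is at most $\oo(w_I)$ by (C4). Its Springer fiber has dimension at most $\ell(w_I)$ by \cite{BM}, because $\sigma$ occurs in that degree.
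\end{Rmk}

\subsection{Finiteness of the number of irreducible modules}

\begin{Thm}\label{thm-finite}
Let $k\ne-h^\vee$. The VOA $L(k,0)$ has finitely many irreducible weak modules from the category $\mathcal O$ if and only if $k+h^\vee\in\Q_{>0}$ and $\OO_k$ is distinguished.
\end{Thm}

\begin{proof}
If $\kappa\notin\Q_{>0}$, every weight occurs. Let $\kappa\in\Q_{>0}$. If $\OO_k$ is not distinguished, then the cell of $w_\rho$ is infinite. Lemma \ref{lem-pi}(1) and Proposition \ref{prop-transfer} give weights $\mu\in\Sigma$ with infinitely many values of $s_\mu$.

Suppose that $\OO_k$ is distinguished, and let $\lambda\in\Sigma$. Then $s=s_\lambda$ centralizes an element of $\OO_k$. So $s$ lies in a finite set, $H_s$ is semisimple, and $\oo(\lambda)$ is distinguished in $H_s$. Each $s$ gives finitely many cosets, and each of these has finitely many dominant weights. Finally, $w_\lambda$ lies in a finite cell by (C3).
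\end{proof}

\begin{Rmk}
Let $\g$ be simply-laced and $\kappa=p/q$ in lowest terms. Then $\OO_k$ depends only on $p$. By Corollary \ref{cor-cell} and \cite[Theorem 4.2.1]{SYZ1}, it is the dense orbit among the nilpotent $e$ with $(\ad e)^{2p}=0$. Comparing with \cite{ADS}, we see that $\Sigma$ is finite if and only if $L(k,0)$ is quasi-lisse.
\end{Rmk}

\subsection{Semisimplicity of weak modules from the category $\mathcal O$}

\begin{Thm}\label{thm-ss}
Let $k\ne-h^\vee$. All weak $L(k,0)$-modules from the category $\mathcal O$ are completely reducible if and only if $k$ is admissible.
\end{Thm}

\begin{proof}
The sufficiency is Arakawa's theorem \cite{Ar}. If $\kappa\notin\Q_{>0}$, then the Verma module $M_\rho$ is a weak $L(k,0)$-module that is not completely reducible. So let $\kappa\in\Q_{>0}$, and suppose that $k$ is not admissible. This means that $w=w_\rho\ne1$. Write $\rho=w\xi$.

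The only left descent of $w$ is the affine simple reflection $s_0$ of $W_P$. Choose a simple reflection $r\in W$ that does not commute with $s_0$. One of $rw$ and $s_0w$, say $x$, has $r$ but not $s_0$ as a left descent. Then $C_x$ occurs in $C_rC_w$, and $C_w$ occurs in $C_{s_0}C_x$. So $x$ lies in the left cell of $w$, and $L=L_{x\xi}$ is a weak $L(k,0)$-module.

Let $e,f\in\g$ and $\Tw$ correspond to $r$. Since $rx<x$, we have $L^{\rm tor}=0$. Also $\langle r\,c_{x\xi},p_\rho\rangle\ne0$, because $C_x$ occurs in $C_rC_w$. By (T3), $L_\rho$ is a composition factor of $\Tw L$. But $e$ acts surjectively on $\Tw L$ and not on $L_\rho$. So $\Tw L$ is not completely reducible.

It remains to see that $\Tw L$ is a weak $L(k,0)$-module. The module $L[f^{-1}]$ is smooth. Let $u$ be a mode of an element of $J(k,0)$. Then so is each $(\ad f)^ju$, and these vanish for large $j$. The identity $f^nu=\sum_j\binom nj((\ad f)^ju)f^{n-j}$, for large $n$, shows that $u$ kills $L[f^{-1}]$. Finally, the lift of $r$ preserves $J(k,0)$.
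\end{proof}

\subsection{Type $G_2$}
The nilpotent orbits of $G_2$ are $G_2$, $G_2(a_1)$, $\tilde A_1$, $A_1$ and $0$. Their Springer fibers have dimensions $0,1,2,3,6$. The first two orbits are the distinguished ones.

\begin{Thm}\label{thm-G2}
Let $\g$ be of type $G_2$, and let $k+4=p/q>0$ in lowest terms. The non-admissible levels and the numbers of irreducible weak $L(k,0)$-modules from the category $\mathcal O$ are as follows.
\[
\begin{array}{c|ccc|cccc}
 & \multicolumn{3}{c|}{3\nmid q} & \multicolumn{4}{c}{3\mid q}\\ \hline
p & 1&2&3 & 1&2&4&5\\
\OO_k & A_1&G_2(a_1)&G_2(a_1) & 0&\tilde A_1&G_2(a_1)&G_2(a_1)\\
\text{number} & \infty&20q^2&73q^2 & \infty&\infty&11q^2&22q^2
\end{array}
\]
\end{Thm}

\begin{proof}
By Corollary \ref{cor-cell} and (C1), the Springer fiber of $\OO_k$ has dimension equal to the number of positive roots $\gamma$ with $(\rho,\gamma)\in\kappa\Z$. The values of $(\rho,\gamma)$ are $1,2,3$ on long roots and $\frac13,\frac43,\frac53$ on short roots. This gives the row of orbits, and Theorem \ref{thm-finite} gives the infinite entries.

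Now let $\OO_k=G_2(a_1)$. We list the four cases in the order $p=2,3,4,5$. The lattice $P+\kappa P^\vee$ consists of $m$ cosets, where $m=q^2$ if $3\nmid q$ and $m=q^2/3$ if $3\mid q$.

First let $s_\lambda=1$. Let $\alpha$ and $\beta$ be the short and long simple roots, and write $\xi=(a,b)$ with $a=(\xi,\alpha^\vee)$ and $b=(\xi,\beta^\vee)$. The group $W_P$ has generators $x,y,z$, where $xy$, $yz$, $xz$ have orders $3,6,2$. If $3\nmid q$, then $(x,y,z)=(s_0,s_\beta,s_\alpha)$ and the affine wall is $a+2b=p$. If $3\mid q$, then $(x,y,z)=(s_0,s_\alpha,s_\beta)$ and the wall is $2a+3b=p$.

The subregular cell consists of the elements other than $1$ with a unique reduced expression \cite{L1}. Its left cells consist of the words ending in $x$, $y$ and $z$, and have $8$, $8$ and $7$ elements. The dominant weights that lie on exactly one wall are
\[ (1,0)\ \text{ for } p=2;\qquad (1,0),(0,1)\ \text{ for } p=4;\qquad (1,0),(2,0),(0,1),(1,1)\ \text{ for } p=3,5. \]
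So $P$ contains $8,31,15,30$ points of $\Sigma$. By transport, so does each of the $m$ cosets.

Next let $s_\lambda\ne1$. Then $\lambda\in\Sigma$ if and only if $H_{s_\lambda}$ has type $A_2$ or $A_1\times A_1$ and $\oo(\lambda)$ is regular, that is, $\lambda$ is dominant and regular. Let $\Delta'\subset\Delta$ be the corresponding subsystem, with weight lattice $P'$. There are three subsystems of type $A_1\times A_1$. The subsystem of type $A_2$ consists of the short roots if $3\nmid q$, and of the long roots if $3\mid q$.

The weights with $n_\gamma(\lambda,\gamma^\vee)\in\Z$ for all $\gamma\in\Delta'$ form $m'$ classes modulo $P'$, where $m'$ is the product of the $n_\gamma$ over a basis of $\Delta'$. Consider an open alcove of the hyperplanes $(\lambda,\gamma^\vee)\in n_\gamma\kappa r_\gamma\Z$, $\gamma\in\Delta'$. Let $N'$ and $N$ be the numbers of points of $P'$ and of $P$ in it. After discarding the weights with $s_\lambda=1$, we find that $\Delta'$ contributes $m'N'-mN$ points of $\Sigma$.

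For $A_2$ we have $m'/m=1,1,3,3$, with $N'=10,28,3,6$ and $N=4,10,3,6$. For $A_1\times A_1$ we have $m'=m$, with $N'=5,16,9,16$ and $N=3,8,5,8$. The totals are
\[ (8+6+6)m,\quad(31+18+24)m,\quad(15+6+12)m,\quad(30+12+24)m. \qedhere \]
\end{proof}

For $k=-2$ we recover the $20$ modules found by direct computation in \cite{ADFLM}. For $k=-1,-\frac83,-\frac73$ there are $73$, $99$ and $198$ modules. At the levels $-\frac53,-\frac43,-\frac23$ of \cite{AL}, the orbit $\OO_k$ is regular, and Theorem \ref{thm-main} gives $3$, $6$ and $12$ modules, in agreement with the lists there.

\appendix

\section{Proof of Proposition \ref{prop-S}}

\subsection{Ward identities}
We follow the method of \cite{Z,M}. Put $x=e^{2\pi iw}$. We regard $N(k,0)$ as the vacuum module for $\g((x-1))=\g((w))$. The cocycle $k\Res(df,f')$ does not depend on the coordinate.

Let $f$ be a meromorphic $\g$-valued function of $w$, with poles only in $\Z+\tau\Z$, such that
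\begin{equation}\label{eq-f} f(w+1)=f(w),\qquad f(w+\tau)=e^{2\pi i\ad z}f(w)-h\quad\text{for some } h\in\h. \end{equation}
It acts on $N(k,0)$ through its Laurent expansion at $w=0$. By the Jacobi identity, $Y(fv,1)=f_>Y(v,1)-Y(v,1)f_<$. Here $f_>$ and $f_<$ are the expansions of $f$ in powers of $x$ just outside and just inside the unit circle. In the trace, we move $f_<$ past $e^{2\pi i(\tau L_0+z)}$ and use cyclicity. This replaces $f_<$ by the outer expansion of $e^{-2\pi i\ad z}f(w+\tau)=f(w)-h$. So $Z=Z_{M_\lambda}$ satisfies
\begin{equation}\label{eq-Ward} Z(fv)=\tfrac1{2\pi i}\,\partial_hZ(v). \end{equation}

If $\alpha(z)\notin\Z+\tau\Z$ for all roots $\alpha$, then every polar part at $0$ is that of a function satisfying \eqref{eq-f}. Such functions are built from the Weierstrass and Kronecker functions. By induction on the PBW filtration, there are differential operators $D_v$ such that every solution of \eqref{eq-Ward} satisfies $Z(v)=D_vZ(\mathbf 1)$. The same induction shows that the formal traces $Z_{M_\lambda}(v)$ are the convergent expansions of $D_v(E_\lambda/R)$.

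The functions $E_\lambda$ span all jets in $z$ at any point. Hence $v\mapsto D_vG$ solves \eqref{eq-Ward} for every function $G$. So $F\in\fS$ if and only if $F/R=Z(\mathbf 1)$ for a solution $Z$ that vanishes on $J(k,0)$.

\subsection{Proof of part (1)}
Stability under $W$ follows by applying a lift of a Weyl group element to $N(k,0)$. The conditions \eqref{eq-f} are unchanged by $z\mapsto z+\gamma$ for $\gamma\in P^\vee$, which gives stability under $A_\gamma$. In both cases $R$ changes only by a constant. By \eqref{eq-SAB}, and since $S^4=1$, it remains to treat $S$.

Let $\Phi_\tau$ be the automorphism of the space $N(k,0)$ induced by $f(w)\mapsto f(\tau w)$. Put $\Phi=\exp(-2\pi i\,z\otimes w)\Phi_\tau$. It fixes $\mathbf 1$ and preserves $J(k,0)$. For a solution $Z$ of \eqref{eq-Ward}, define
\[ \tilde Z(v;\tau,z)=e^{-\pi ik(z,z)/\tau}Z(\Phi v;-1/\tau,z/\tau). \]
If $f$ satisfies \eqref{eq-f}, then $f'(w)=e^{-2\pi iw\ad z}f(\tau w)+wh$ satisfies it with $(-1/\tau,z/\tau,h/\tau)$ in place of $(\tau,z,h)$. By the residue theorem, the $\h$-component of $f$ has residue $h/2\pi i$. Taking the cocycle into account, we get
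\[ \Phi f=\bigl(f'-h\otimes w-k(z,h)/\tau\bigr)\Phi,\qquad \tfrac1{2\pi i}\partial_h\Phi=-(h\otimes w)\Phi. \]
Substitute these into the two sides of \eqref{eq-Ward} for $\tilde Z$. The terms with $f'$ agree by \eqref{eq-Ward} for $Z$, and the terms with $h\otimes w$ are equal. The scalar term matches the derivative of the exponential factor. So $\tilde Z$ is a solution, and it vanishes on $J(k,0)$ if $Z$ does.

Finally, $R(-1/\tau,z/\tau)$ equals $e^{\pi ih^\vee(z,z)/\tau}R(\tau,z)$ times a function of $\tau$. So if $Z(\mathbf 1)=F/R$, then $\tilde Z(\mathbf 1)$ is $SF/R$ times a nonvanishing function of $\tau$. Since the $D_v$ involve no derivatives in $\tau$, we conclude that $SF\in\fS$. \qed

\subsection{Proof of part (2)}
By \eqref{eq-SAB} and part (1), it is enough to show that $\sum_{\nu'\in W\nu}A_{\nu'/\kappa}$ preserves $\fS\cap\cT$.

Write $F\in\fS\cap\cT$ as $\langle\varphi,E_\lambda\rangle$, where $\varphi$ is a sum of derivatives of point masses in the variable $\lambda$. For an operator $u$ that commutes with $\h$ and $L_0$, put
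\[ \operatorname{Tr}_\varphi(u)=\bigl\langle\varphi,\ \tr_{M_\lambda}u\,e^{2\pi i(\tau L_0+z)}\bigr\rangle. \]
This is a formal sum of exponentials in $(\tau,z)$ with polynomial coefficients. Each exponential receives finitely many contributions. As in Lemma \ref{lem-based}, the condition $F\in\fS$ means that $\operatorname{Tr}_\varphi(o(v))=0$ for all $v\in J(k,0)$ of $\h$-weight zero.

We claim that $\operatorname{Tr}_\varphi(u)=0$ for every product $u=a_1\cdots a_mv(j)$ of weight zero, where the $a_i\in\hg$ are weight vectors and $v\in J(k,0)$. Write $u=a_1u'$ and use induction on $m$. If $a_1\in\h$, it contributes a derivative in $z$. If $a_1$ has weight $\beta\ne0$, then cyclicity gives $(1-e^{\beta})\operatorname{Tr}_\varphi(u)=\operatorname{Tr}_\varphi([a_1,u'])$. The commutator is a sum of shorter products of the same kind, and $1-e^\beta$ is formally invertible. This proves the claim.

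We now use a theorem of Kac \cite{K}. Let $f$ be a holomorphic function on $\{\Lambda\in\hat\h^*\mid\operatorname{Re}\Lambda(K)>0\}$ that is invariant under the affine Weyl group. Then there is a formal sum
\[ z_f=\sum_\beta\sum_jg_{\beta,j}\,y_{\beta,j}\,x_{\beta,j} \]
that acts as the scalar $f(\Lambda)$ on the Verma module of highest weight $\Lambda-\hat\rho$. Here $x_{\beta,j}\in\mathcal U(\hat{\mathfrak n}_+)$ and $y_{\beta,j}\in\mathcal U(\hat{\mathfrak n}_-)$ have weights $\beta$ and $-\beta$, the inner sums are finite, and the $g_{\beta,j}$ are holomorphic functions of the weight.

Take $f(\Lambda)=\sum_{\nu'\in W\nu}\exp(2\pi i\Lambda(\nu')/\Lambda(K))$, which is invariant because $\nu\in P$. Then $f\varphi$ corresponds to $\sum_{\nu'}A_{\nu'/\kappa}F$. For $u$ as in the claim,
\[ \operatorname{Tr}_{f\varphi}(u)=\operatorname{Tr}_\varphi(z_fu)=\sum_{\beta,j}g_{\beta,j}\cdot\operatorname{Tr}_\varphi(y_{\beta,j}x_{\beta,j}u)=0. \]
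Here $g_{\beta,j}$ acts on each exponential polynomial as a differential operator with constant coefficients, and only finitely many $\beta$ contribute to each exponential. \qed

\section{Proof of Lemma \ref{lem-pi}}

Put $\oo=\oo(\lambda)$. Let $H'$ be the adjoint group of $H_s$, so that $W_\Xi=W(H')\ltimes X_s$. The algebra $\C[W_\Xi]$ is a finite module over the central subalgebra $\mathcal Z=\C[X_s]^{W(H')}$. We will use the relation $C_{w_\lambda}C_{w_I}=|W_I|C_{w_\lambda}$.

\subsection{Infinite cells}
Let $\mathcal A$ be the quotient of $\C[W_\Xi]$ by the span of the $C_x$ with $\oo(x)\not\ge\oo$. The $C_x$ with $x\in\mathbf c$ span an ideal $\mathfrak k$ of $\mathcal A$. Put $\mathfrak b=\mathfrak k\,C_{w_I}\mathfrak k$. By (C4), an irreducible $\mathcal A$-module that is not killed by $\mathfrak b$ has support $\oo$. It also has a nonzero $W_I$-fixed vector.

Suppose that only finitely many weights occur in these modules. Then an ideal $\mathfrak a\subset\mathcal Z$ of finite codimension kills them all. So $\mathfrak{ab}$ lies in the Jacobson radical of $\mathcal A$, which is nilpotent. Hence $\mathfrak a^n\mathfrak b^n=0$ for some $n$. Since $\mathfrak b^n$ is a finitely generated $\mathcal Z$-module, it is finite-dimensional.

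On the other hand, by (C2) some product $C_{w_\lambda}C_{w_I}C_y$ with $y\in\mathbf c$ is a nonzero element of $\mathfrak b$. By (C1), every $C_x$ with $x\in\mathbf c$ then occurs in an element of $\mathfrak b$ with nonnegative coefficients. By (C2), $C_x$ occurs in a product $C_{x'}C_{x''}$ with $x',x''\in\mathbf c$. So by induction the same statement holds for $\mathfrak b^n$. As $\mathfrak b^n$ is finite-dimensional, $\mathbf c$ is finite. This proves part (1). \qed

\subsection{Finite cells}
We use a Perron--Frobenius argument, as in \cite{KM}. Let $\Gamma\subset\mathbf c$ be a left cell. By (C2), the element $u=\sum_{x\in\mathbf c}C_x$ acts on $[\Gamma]$ by a matrix with positive entries. The projection $\varepsilon$ onto its Perron--Frobenius eigenline is a polynomial in $u$. It has rank one and positive entries. So it is nonzero on exactly one composition factor $\pi$ of $[\Gamma]$, and
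\[ \tr_\pi(\varepsilon a)=\tr_{[\Gamma]}(\varepsilon a)\qquad\text{for all } a\in\C[W_\Xi]. \]
By (C4), $\pi$ has support $\oo$. Since $C_{w_\lambda}$ acts nontrivially on $[\Gamma]$, the matrix of $C_{w_I}$ is nonnegative and nonzero. So $\tr_\pi(\varepsilon C_{w_I})>0$, and $\pi^{W_I}\ne0$.

Let $t$ be a weight of $\pi$. It centralizes an element of $\oo$, which is distinguished by (C3). So $t$ has finite order, say $n$. We must show that $t=1$.

For a representation $V$ of $H'$, let $z_V\in\mathcal Z$ be its character. We claim that $z_V$ acts on $[\Gamma]$ by a nonnegative matrix. The element $z_V$ is the class of Gaitsgory's central sheaf, and convolution with this sheaf preserves perversity \cite{G,AB}. The simple perverse sheaves have classes $(-1)^{\ell(x)}C_x$. Hence the $(x,y)$ entry of $z_V$, multiplied by $(-1)^{\ell(x)+\ell(y)}$, is nonnegative. It is therefore enough to show that this entry vanishes when $\ell(x)+\ell(y)$ is odd.

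Lift $z_V$ to Bernstein's central element of the Hecke algebra over $\C[v,v^{-1}]$. Translations in $X_s$ have even length, so the $(x,y)$ entry of the lift lies in $v^{\ell(x)+\ell(y)}\C[v^2,v^{-2}]$. The cell module is the pullback, under Lusztig's homomorphism, of a module over the asymptotic algebra of $\mathbf c$. That algebra is semisimple and does not depend on $v$ \cite{L2}. By \cite[Theorem 4.2]{L4}, the lift acts on each simple summand by a scalar $\tr_V(s'v^h)$. Here $s'$ is semisimple and $h$ is the neutral element of an $\mathfrak{sl}_2$-triple for $\oo$. Distinguished orbits are even, so these scalars lie in $\C[v^2,v^{-2}]$. Hence so do all entries, and the claim follows.

The element $z_V$ acts on $\pi$ by the scalar $\tr_V(t)$. Therefore $\tr_V(t)=\tr_{[\Gamma]}(\varepsilon z_V)\ge0$ for every $V$. Suppose that $t\ne1$. Let $U$ be the irreducible representation of $\operatorname{Lie}H'$ whose highest weight is $n-1$ times the half sum of the positive roots. By Weyl's formula,
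\[ \tr_{U\otimes U^*}(t)=\prod_{\gamma>0}\bigl|1+\gamma(t)+\dots+\gamma(t)^{n-1}\bigr|^2=0. \]
But $U\otimes U^*$ contains the trivial representation, so this trace is at least $1$. This contradiction proves part (2). \qed

\end{document}
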